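\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\setlist[enumerate,1]{label={\rm(\arabic*)}}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\renewcommand{\P}{\mathbb P}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\sO}{\mathcal O}
\newcommand{\sY}{\mathcal Y}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\Bir}{\operatorname{Bir}}
\newcommand{\Mov}{\overline{\operatorname{Mov}}}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\reg}{\mathrm{reg}}

\title[Finiteness of indecomposable rational maps]{Primitive monodromy and the finiteness of rational maps onto Calabi--Yau and hyperk\"ahler manifolds}
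\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For a Calabi--Yau or hyperk\"ahler manifold $X$ of Picard number one and of any dimension, we show that all but finitely many covers of $X$ with given degree and primitive monodromy are of general type. In particular, $X$ has only finitely many indecomposable rational self-maps of each degree. For a projective hyperk\"ahler manifold with $b_2\geq5$ and any Picard number, we show that the indecomposable covers of given degree by $K$-trivial varieties are finite in number up to birational automorphisms. Both results come from a general inequality between the ramification divisor and the branch divisor.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $X$ be a complex projective manifold with trivial canonical bundle. If $X$ is simply connected, every surjective endomorphism of $X$ is an automorphism, but $X$ may well have rational self-maps of higher degree. The standard examples are multiplication maps along a fibration in abelian varieties. Voisin found examples which need no fibration: the degree $16$ self-map $\psi$ of the variety $F$ of lines on a cubic fourfold, and its analogues on Calabi--Yau varieties of linear spaces in larger cubics; see \cite{Voi04,Ame09}. She also constructed a degree $6$ map from $F\times F$ onto the LLSvS eightfold; see \cite{Voi16}.

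Little is known about such maps in general. Rational maps onto a variety of general type are controlled by the Kobayashi--Ochiai finiteness theorem \cite{KO75}, and birational maps of hyperk\"ahler manifolds by the Torelli theorem \cite{Mar11}. F.~and L.~Giovenzana \cite{GG26} point out that nothing comparable is available for finite rational maps of hyperk\"ahler manifolds. One obstacle is that the degree of a rational map gives no obvious bound on the degree of its equations or of its branch divisor. Self-maps of K3 surfaces were studied by Dedieu \cite{Ded09} and Chen \cite{Che10}, and Galois rational maps between Calabi--Yau manifolds by Verni \cite{Ver25}. The degrees of the self-maps of $F$ are the subject of \cite[Problem~9]{EHK26}.

In this paper we prove finiteness theorems for these maps in every dimension. The relevant hypothesis is on the monodromy group, which has to be primitive. This holds for the Voisin map of a general cubic fourfold, whose monodromy group is $S_{16}$ by \cite[Theorem~4.4]{GG26}, and every generically finite map of degree greater than one is a composition of maps with primitive monodromy.

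\bigskip

We fix some terminology before stating the results. A \emph{cover} of a normal projective variety $X$ is a dominant generically finite rational map $Y\dashrightarrow X$. Two covers are identified if they are birational over $X$, so a cover is the same as a finite extension of $\C(X)$. Its \emph{branch divisor} $B\subset X$ is the reduced divisor over which the normalisation of $X$ in $\C(Y)$ ramifies. A cover of degree at least $2$ is \emph{indecomposable} if there is no field strictly between $\C(X)$ and $\C(Y)$, that is, if its monodromy group is primitive. We make no assumption on the singularities of $B$.

In Section~\ref{sec:ramification} we compare the ramification divisor with the pullback of $B$. The first is only a part of the second, and it can be far less positive: for $\psi$ the branch divisor is ample, while the ramification divisor is contractible. We show that this cannot happen when $B$ is large.

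\begin{theorem}[see Corollary~\ref{cor:big}]\label{thm:A}
There is a constant $C=C(n,d)$ with the following property. Let $X$ be a smooth projective variety of dimension $n\geq 2$ with a very ample divisor $A$. Let $Y\to X$ be an indecomposable cover of degree $d$, with $Y$ smooth and projective. If $B-C\bigl(K_X+(2n+1)A\bigr)$ is big, then $K_{Y/X}$ is big.
\end{theorem}

For smooth finite covers of $\P^n$, the ramification divisor is always ample by a theorem of Ein \cite{Ein82}. In Section~\ref{sec:rank-one} we prove that over any base of Picard number one it is big, with finitely many indecomposable exceptions in each degree. For varieties with trivial canonical class this is our first main result.

\begin{theorem}[see Theorem~\ref{thm:rank-one} and Corollary~\ref{cor:self-maps}]\label{thm:B}
Let $X$ be a projective manifold of Picard number one with $K_X\equiv0$ and $H^1(X,\sO_X)=0$, and let $d\geq2$.
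\begin{enumerate}
\item All but finitely many indecomposable covers of $X$ of degree $d$ are of general type.
\item There are only finitely many indecomposable rational self-maps of $X$ of degree~$d$.
\end{enumerate}
\end{theorem}

This applies to the variety of lines and the LLSvS eightfold of a very general cubic fourfold, and to every Calabi--Yau manifold of Picard number one. The Voisin map shows that the exceptions in (1) do occur.

In Section~\ref{sec:hk} we remove the assumption on the Picard number for hyperk\"ahler manifolds. The group $\Bir(X)$ of birational automorphisms, which may now be infinite, acts on the covers of $X$ by composition. We call a cover \emph{$K$-trivial} if its source is birational to a $\Q$-factorial terminal projective variety with numerically trivial canonical class, for instance to a hyperk\"ahler manifold, an abelian variety, or a product of these.

\begin{theorem}[see Theorem~\ref{thm:hk}]\label{thm:C}
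Let $X$ be a projective hyperk\"ahler manifold with $b_2(X)\geq5$. For each $d$, the indecomposable $K$-trivial covers of $X$ of degree $d$ form finitely many orbits under $\Bir(X)$.
\end{theorem}

When the N\'eron--Severi lattice represents zero, the proof uses the hyperk\"ahler SYZ theorem, recently established in \cite{EM26,Ope26}. Theorems~\ref{thm:A} and~\ref{thm:B} do not depend on it. Our results concern one degree at a time, and they do not decide which degrees occur.

The proof of Theorem~\ref{thm:A} builds on two ideas from the theory of surfaces. One is Nori's use of the neighbourhood of a curve lifted to a cover \cite{Nor83}. The other is Kulikov's application of the Hodge index theorem to a fibre product of generic covers \cite{Kul99}. We lift the ramification divisor to $Y\times_XY$ by means of the local monodromy, and we bound the self-intersection of the lift from below for arbitrary singularities. Applying the Hodge index theorem $n-1$ times then shows that the adjoint divisors of two adjacent sheets are comparable. Primitivity extends the comparison to all the sheets.

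\section{The ramification of an indecomposable cover}\label{sec:ramification}

In this section we prove the inequality on which the rest of the paper depends. Let $X$ be a normal projective variety of dimension $n\geq2$, let $A$ be a very ample divisor on it, and put
\[
M:=K_X+(2n+1)A.
\]
We also write $A$ for its pullbacks. We write $D\preceq D'$ if $D'-D$ is pseudo-effective. This relation is preserved by pullback and by pushforward along surjective generically finite morphisms of $\Q$-factorial projective varieties.

Fix a cover of $X$ of degree $d$ with branch divisor $B$. A \emph{model} of it is a morphism $\pi\colon Y\to X$ representing it, with $Y$ normal and projective. A prime divisor $v\subset Y$ is \emph{exceptional} if $\pi(v)$ has codimension at least $2$. Otherwise it has a ramification index $e_v\leq d$, and we call it \emph{ramified} if $e_v\geq2$. We set
\[
B_Y:=\sum e_v\,v,
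\]
where $v$ runs over the non-exceptional prime divisors lying over $B$.

\begin{theorem}\label{thm:inequality}
There is a constant $C=C(n,d)\geq1$ such that, if the cover is indecomposable and
\begin{equation}\label{eq:large}
B\cdot A^{n-1}\geq M\cdot A^{n-1},
\end{equation}
then every smooth model $Y_1$ satisfies
\[
B_{Y_1}\preceq C\bigl(K_{Y_1}+(2n+1)A\bigr).
\]
\end{theorem}

Before turning to the proof, we deduce Theorem~\ref{thm:A}. Suppose that $X$ is $\Q$-factorial and terminal. On a smooth model $\pi\colon Y_1\to X$ we have
\[
K_{Y_1}=\pi^*K_X+E,
\]
where $E$ is an effective $\Q$-divisor whose support consists of all the ramified and all the exceptional divisors.

\begin{definition}
The cover has \emph{big ramification} if $E$ is big.
\end{definition}

This does not depend on the smooth model. When $K_X\equiv 0$, it means that $Y_1$ is of general type.

\begin{corollary}\label{cor:big}
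Let $X$ be $\Q$-factorial and terminal. An indecomposable cover of degree $d$ for which $B-CM$ is big has big ramification.
\end{corollary}

\begin{proof}
The ramification divisor of a general projection $X\to\P^n$ lies in $|K_X+(n+1)A|$, so $M\cdot A^{n-1}>0$ and \eqref{eq:large} holds. Write $\pi^*B=B_{Y_1}+E'$, with $E'$ effective and exceptional. Theorem~\ref{thm:inequality} gives
\[
\pi^*(B-CM)\preceq CE+E'.
\]
Thus $CE+E'$ is big, and it has the same support as $E$.
\end{proof}

\subsection{Lifting the ramification to the fibre product}\label{ssec:lifting}

For the rest of the section, $\pi\colon Y\to X$ is a relative minimal model of the cover. This means that $Y$ is $\Q$-factorial and terminal and that $K_Y$ is $\pi$-nef. Such a model exists by \cite{BCHM10}, because $\pi$ is generically finite. We put
\[
N:=K_Y+(2n+1)A.
\]
Let $\varphi\colon Y\to\P^n$ be the composition of $\pi$ with a general linear projection $X\to \P^n$. The projection is \'etale at the general point of each component of $B$. Hence the ramification divisor
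\[
R\in|K_Y+(n+1)A|
\]
of $\varphi$ contains each ramified divisor $v$ with multiplicity $e_v-1$.

\begin{lemma}\label{lem:N}
The divisor $N-A$ is nef, and $N$ is big and semiample. If $V$ is a reduced sum of ramified divisors, then $V\preceq N$.
\end{lemma}

\begin{proof}
A $K_Y$-negative extremal ray is spanned by a curve $\ell$ with $K_Y\cdot\ell\geq-2n$; see \cite[Theorem~3.7]{KM98}. This curve is not contracted by $\pi$, so $A\cdot\ell\geq1$. Therefore $K_Y+2nA$ is nef. As $N-K_Y$ is nef and big, $N$ is semiample by \cite[Theorem~3.3]{KM98}. Finally, $V\leq R\preceq N$.
\end{proof}

Let $v$ be a ramified divisor, and put $e=e_v$ and $\zeta=\exp(2\pi i/e)$. At the points of a dense open subset $v^\circ\subset v$, both $\pi$ and $\varphi$ are given in suitable analytic coordinates by
\begin{equation}\label{eq:normal-form}
(z_1,\ldots,z_n)\longmapsto(z_1,\ldots,z_{n-1},z_n^e).
\end{equation}
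The map $z_n\mapsto\zeta z_n$ is the only germ of an automorphism over $X$, or over $\P^n$, which fixes $v$ pointwise and multiplies the normal direction by $\zeta$. These germs therefore glue to a germ $\iota_v$ along $v^\circ$. The graph of $\iota_v$ lies in a single irreducible component
\[
\Gamma_v\subset Y\times_XY,
\]
which dominates $X$ and is not the diagonal. There are at most $d-1$ components $\Gamma$ with these two properties. For each of them, the projections $p_1,p_2\colon\Gamma\to Y$ are generically finite of degree less than $d$.

We shall work on surface sections of $Y$. Fix $m$ such that $|mN|$ is free, and let
\[
S=H_1\cap\dots\cap H_{n-2},
\]
where each $H_i$ is a general member either of $|A|$ or of $|mN|$. For $n=2$ we take $S=Y$. Since $Y$ is terminal, it is smooth in codimension $2$. Both linear systems define morphisms which are generically finite on $Y$, on each ramified divisor and, through $p_1$, on each $\Gamma$. Bertini's theorem then shows that
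\begin{itemize}
\item $S$ is a smooth irreducible surface contained in $Y_\reg$;
\item $c_v:=v\cap S$ is a reduced irreducible curve which meets $v^\circ$ and lies in no other component of $R$;
\item $S_\Gamma:=p_1^{-1}(S)\subset\Gamma$ is an irreducible and generically reduced surface.
\end{itemize}

The following is the main local-to-global estimate.

\begin{proposition}\label{prop:lift}
Let $v$ be a ramified divisor. There are a resolution $\wt S_v\to S_{\Gamma_v}$ and an irreducible curve $\wt c_v\subset\wt S_v$ such that $p_1$ and $p_2$ agree on $\wt c_v$, map it birationally onto $c_v$, and
\[
\wt c_v^{\,2}\geq-(d+5)\,N\cdot c_v.
\]
\end{proposition}

\begin{proof}
We write $c=c_v$ and $k=N\cdot c$. The self-intersection of $c$ on $S$ is $c^2=v\cdot c$. We shall blow up $S$ until $\iota_v$ extends along the whole strict transform of $c$, and count the blow-ups.

First we resolve the singularities of $c$. Let $S_0\to S$ be obtained by blowing up its singular points, including the infinitely near ones, and let $m_i\geq2$ be their multiplicities. Let $c_0\subset S_0$ be the strict transform, and put $\delta=p_a(c)-g(c_0)$. Then
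\begin{equation}\label{eq:c0}
c_0^2=c^2-\sum m_i^2\geq c^2-2\sum m_i(m_i-1)=c^2-4\delta.
\end{equation}
By Bertini's theorem, the $H_i$ cut out on the normalisation $v^\nu$ of $v$ a smooth curve contained in the smooth locus, and this curve is $c_0$. Adjunction on $Y$ and on $v^\nu$ gives
\[
2\delta=(K_Y+v)\cdot c-K_{v^\nu}\cdot c_0.
\]
The bundle $\Omega^{n-1}_{\P^n}(n)$ is globally generated, and $\varphi$ is an immersion on $v^\circ$. Hence $K_{v^\nu}\cdot c_0\geq-nA\cdot c$, and
\begin{equation}\label{eq:delta}
0\leq2\delta\leq k+c^2.
\end{equation}

Next we attach two integers to each point $x\in c_0$. Let $\alpha_x$ be the multiplicity at $x$ of the pullback to $c_0$ of the effective divisor $R-(e-1)v$. Then
\begin{equation}\label{eq:alpha}
0\leq\sum_x\alpha_x\leq k-(e-1)c^2.
\end{equation}
Let $\gamma_x$ be the order of vanishing at $x$ of the homomorphism
\[
\varphi^*\Omega^{n-1}_{\P^n}\big|_{c_0}\longrightarrow\sO(K_Y+v)\big|_{c_0},\qquad \eta\longmapsto\varphi^*\eta\wedge\frac{dh}{h},
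\]
where $h$ is a local equation of $v$. This homomorphism is surjective over $v^\circ$. Using again that $\Omega^{n-1}_{\P^n}(n)$ is globally generated, we get
\begin{equation}\label{eq:gamma}
\sum_x\gamma_x\leq(K_Y+v+nA)\cdot c\leq k+c^2.
\end{equation}
Note that \eqref{eq:delta} and \eqref{eq:alpha} imply $|c^2|\leq k$.

At each $x$, we blow up $\gamma_x+\max(\alpha_x,\gamma_x)$ times in succession the point over $x$ on the strict transform of $c_0$. Let $S'$ be the resulting surface, $c'\subset S'$ the strict transform, and $j\colon S'\to Y$ the natural map. By \eqref{eq:c0}--\eqref{eq:gamma},
\[
(c')^2\geq c^2-4\delta-\sum_x(\alpha_x+2\gamma_x)\geq-5k+(e-4)c^2\geq-(d+5)k.
\]

Given $x$, we may number the local coordinates $x_1,\dots,x_n$ on $\P^n$ so that the order $\gamma_x$ is attained by $\eta=dx_1\wedge\dots\wedge dx_{n-1}$. Lemma~\ref{lem:local} of the appendix then shows that $\iota_v\circ j$ extends holomorphically across the point of $c'$ over $x$. We thus obtain a holomorphic map $\iota\colon U\to Y$ on a connected analytic neighbourhood $U$ of $c'$, and $\iota=j$ on $c'$.

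Let $\Sigma\subset S'\times Y$ be the strict transform of $S_{\Gamma_v}\subset S\times Y$. By the identity theorem, the graph of $\iota$ is contained in $\Sigma$. It is a smooth irreducible component of the analytic space $\Sigma\cap(U\times Y)$, so it lifts to an open subset of the normalisation of $\Sigma$. Let $\wt S_v$ be the minimal resolution of this normalisation. It contains $U$ as an open subset, and we take $\wt c_v=c'$.
\end{proof}

\subsection{Comparing the sheets}

Given a component $\Gamma$ as above, we write $N_1=p_1^*N$ and $N_2=p_2^*N$ on a resolution of $\Gamma$. The next statement does not require the cover to be indecomposable.

\begin{proposition}\label{prop:compare}
There is a constant $C_1=C_1(n,d)\geq1$ such that, if \eqref{eq:large} holds, then $N_2\preceq C_1N_1$ for some non-diagonal component $\Gamma\subset Y\times_XY$ dominating $X$.
\end{proposition}

\begin{proof}
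Over each component of $B$ lies a ramified divisor. We can therefore choose $\Gamma$ so that the sum $V$ of the ramified divisors $v$ with $\Gamma_v=\Gamma$ satisfies
\[
V\cdot A^{n-1}\geq\tfrac1d\,B\cdot A^{n-1}>0.
\]
Put $Q=N_1+N_2$ and, for $0\leq i\leq n-1$,
\[
t_i:=V\cdot N^i\cdot A^{n-1-i},\qquad w_i:=Q\cdot N_1^i\cdot A^{n-1-i},\qquad r_i:=w_i/t_i.
\]
Here $t_i$ is computed on $Y$, and it is positive by Lemma~\ref{lem:N}, while $w_i$ is computed on $\Gamma$. We bound $r_i$ by induction on $i$.

By the ramification formula and \eqref{eq:large},
\[
N\cdot A^{n-1}=d\,M\cdot A^{n-1}+\sum_v(e_v-1)\,v\cdot A^{n-1}\leq2d\,B\cdot A^{n-1}.
\]
Since $w_0\leq2d\,N\cdot A^{n-1}$, we get $r_0\leq4d^3$.

Let $1\leq i\leq n-1$, and let $S$ be cut out by $i-1$ members of $|mN|$ and $n-1-i$ members of $|A|$. Choose a resolution $\wt S$ of $S_\Gamma$ which dominates the surfaces $\wt S_v$ of Proposition~\ref{prop:lift} for all $v\subset V$. We divide all intersection numbers on $\wt S$ by $m^{i-1}$.

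Let $\theta_v$ be the total transform of $\wt c_v$ on $\wt S$, and put $\theta=\sum\theta_v$. If $v\neq v'$, the pushforward of $\theta_{v'}$ to $\wt S_v$ is effective and does not contain $\wt c_v$, because $p_1$ maps it into $c_{v'}$. Hence $\theta_v\cdot\theta_{v'}\geq0$. With $C_0=d+5$, Proposition~\ref{prop:lift} gives
\[
\theta^2\geq-C_0t_i,\qquad\theta\cdot A=t_{i-1},\qquad\theta\cdot N_1=\theta\cdot N_2=t_i.
\]
Moreover, $Q\cdot A=w_{i-1}$ and $Q^2\geq Q\cdot N_1=w_i$ on $\wt S$. The class
\[
D:=\theta+\frac{C_0t_i}{t_{i-1}}\,A
\]
therefore satisfies
\[
D^2\geq C_0t_i>0\qquad\text{and}\qquad D\cdot Q=t_i\,(2+C_0r_{i-1}).
\]
The Hodge index theorem gives $Q^2\,D^2\leq(D\cdot Q)^2$, whence
\[
r_i\leq\frac{(2+C_0r_{i-1})^2}{C_0}.
\]

It follows that $r_{n-1}\leq r$ for some integer $r$ depending only on $n$ and $d$. Since $V\preceq N$, we have $t_{n-1}\leq N^n\leq N_1^n$, and so
\[
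N_2\cdot N_1^{n-1}\leq w_{n-1}\leq r\,N_1^n.
\]
By Siu's criterion \cite[Theorem~2.2.15]{Laz04}, a difference $D_1-D_2$ of nef classes is big if $D_1^n>nD_1^{n-1}\cdot D_2$. Thus $(nr+1)N_1-N_2$ is big.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:inequality}]
The inequality is preserved by pushforward to a lower model, so we may assume that $Y_1$ dominates $Y$. Let $G$ be the monodromy group. Let $\wh Y$ be a smooth model of the Galois closure on which the $d$ embeddings of $\C(Y)$ define morphisms $q_1,\ldots,q_d\colon\wh Y\to Y$, and such that $q_1$ factors through $Y_1$.

Let $\Gamma$ be as in Proposition~\ref{prop:compare}, and draw an arrow $i\to j$ if $(q_i,q_j)$ maps $\wh Y$ onto $\Gamma$. The arrows form a non-diagonal $G$-orbit of pairs, and $q_j^*N\preceq C_1\,q_i^*N$ for each of them. As $G$ is transitive, the number of indices which can be reached from $i$ by following arrows is independent of $i$. Reachability is therefore a $G$-invariant equivalence relation. Since $G$ is primitive, every index can be reached from $1$, and
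\begin{equation}\label{eq:all-sheets}
\sum_{j=1}^d q_j^*N\preceq d\,C_1^d\,q_1^*N.
\end{equation}

Let $V$ now be the sum of all the ramified divisors of $Y$, and let $w\subset\wh Y$ be a prime divisor dominating a component of $B$. The inertia group of $w$ moves some sheet, so $q_j(w)$ is a ramified divisor for some $j$. The coefficient of $w$ in $q_j^*V$ is then at least $e_w/d$. By Lemma~\ref{lem:N} and \eqref{eq:all-sheets},
\[
B_{\wh Y}\leq d\sum_jq_j^*V\preceq d^2C_1^d\,q_1^*N.
\]
We push this forward to $Y_1$ and divide by the degree of $\wh Y\to Y_1$. The left-hand side becomes $B_{Y_1}$. Since $Y$ is terminal, the pullback of $N$ to $Y_1$ is at most $K_{Y_1}+(2n+1)A$. The theorem follows with $C=d^2C_1^d$.
\end{proof}

\section{Almost all indecomposable covers are of general type}\label{sec:rank-one}

In this section $X$ is a $\Q$-factorial terminal projective variety of dimension at least $2$ and of Picard number one. Corollary~\ref{cor:big} bounds the degree of the branch divisor of an indecomposable cover whose ramification is not big. To obtain finiteness, we show that such a branch divisor cannot move.

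\begin{theorem}\label{thm:rank-one}
For each $d$, all but finitely many indecomposable covers of $X$ of degree $d$ have big ramification. If $K_X\equiv0$, all but finitely many of them are of general type.
\end{theorem}

The rigidity statement which we need is the following.

\begin{proposition}\label{prop:moving}
Let $T$ be a smooth curve and $\sY$ a cover of $X\times T$ whose fibre $Y_t$ over a general point $t\in T$ is an indecomposable cover of $X$. Suppose that the branch divisor of $\sY$ has a component dominating both $X$ and $T$. Then $Y_t$ has big ramification for very general $t$.
\end{proposition}

We first explain how it implies the theorem.

\begin{proof}[Proof of Theorem~\ref{thm:rank-one}]
Suppose that the set $\mathcal S$ of indecomposable covers of degree $d$ whose ramification is not big is infinite. By purity of the branch locus, the covers with a given branch divisor $B$ come from \'etale covers of $X_\reg\setminus B$. There are finitely many of these of degree $d$, since the fundamental group is finitely generated. So the members of $\mathcal S$ have infinitely many distinct branch divisors, and these have bounded degree by Corollary~\ref{cor:big}. We choose an irreducible subvariety $T$ of the Chow variety, of positive dimension, in which they are Zariski dense. Let $B_t$ be the divisor corresponding to $t\in T$.

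After shrinking $T$, we may assume that it is smooth and that
\[
U:=\{(x,t)\mid x\in X_\reg\setminus B_t\}\longrightarrow T
\]
is a topological fibre bundle with a constant section; see \cite[Corollaire~5.1]{Ver76}. Then $\pi_1(U)=\pi_1(U_t)\rtimes\pi_1(T)$. After a finite \'etale base change, each of the finitely many homomorphisms $\pi_1(U_t)\to S_d$ is invariant under $\pi_1(T)$, and hence extends to $\pi_1(U)$. We obtain in this way a cover $\sY$ of $X\times T$ with indecomposable fibres such that, for a dense set of points $t$, the fibre $Y_t$ belongs to $\mathcal S$ and has branch divisor $B_t$. In particular, the branch divisor of $\sY$ has a component dominating both $X$ and $T$.

Shrinking $T$ again, we may take $\sY$ smooth and projective over $T$. If the generic fibre had big ramification, then by Kodaira's lemma so would all the fibres over a dense open subset. Thus the very general fibre does not have big ramification. Restricting to a general complete intersection curve through a very general point of $T$, we contradict Proposition~\ref{prop:moving}.
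\end{proof}

For the proposition we use two positivity results which originate in the work of Viehweg. Let $f\colon\sY\to X'$ be a surjective morphism of projective manifolds whose general fibre is a connected curve of genus at least $2$, and put $\Lambda_m=\det f_*\omega_{\sY/X'}^{\otimes m}$.
\begin{enumerate}[label={\rm(\alph*)}]
\item If the general fibres are not all isomorphic, then $\kappa(\Lambda_m)\geq1$ for some $m$; see \cite[Theorem~1.1]{Kaw85}.
\item Suppose that the discriminant of $f$ and its preimage are simple normal crossing divisors. Then $\varepsilon f^*\Lambda_m\preceq K_{\sY/X'}+E'$ for some $\varepsilon>0$ and some effective $\Q$-divisor $E'$ whose image in $X'$ has codimension at least $2$; see \cite[Theorem~3.4]{CP17}.
\end{enumerate}

\begin{proof}[Proof of Proposition~\ref{prop:moving}]
After compactifying and making a base change, we may assume that $T$ is projective of genus at least $2$. We regard $\sY$ as a family of curves over $X$. Choose a resolution $X'\to X$ and a smooth projective model $\sY$ with morphisms to $T$ and to $X'$, such that $f\colon\sY\to X'$ satisfies the normal crossing hypothesis in (b).

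The general fibre of $f$ is connected. Indeed, $Y_t\to X'$ factors through the finite part $X_1\to X'$ of the Stein factorisation of $f$. If this had degree greater than one, then $Y_t$ would be birational to $X_1$ by indecomposability, and its branch divisor would not depend on $t$.

The fibre of $f$ over a general point $x$ is thus a smooth connected curve with a finite map to $T$, so its genus is at least $2$. By hypothesis, one of the branch points of this map varies with $x$. By the theorem of de Franchis, a fixed curve has only finitely many non-constant maps to $T$. Hence the general fibres of $f$ are not all isomorphic.

By (a), a multiple of some $\Lambda_m$ is represented by an effective divisor with a component that is not exceptional over $X$. The image of this divisor in $X$ is ample, because $X$ has Picard number one. We combine this with (b) and with the effectivity of $K_{X'/X}$, and obtain
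\[
\varepsilon' A\preceq K_{\sY/X}+E''
\]
for some $\varepsilon'>0$ and some effective $\Q$-divisor $E''$ whose image in $X$ has codimension at least $2$. A pseudo-effective class restricts to a pseudo-effective class on a very general fibre $Y_t$. On this fibre, $K_{\sY/X}$ restricts to the ramification divisor $E$, and $E''$ restricts to an exceptional divisor, which is supported in $E$. So $E$ is big.
\end{proof}

\begin{corollary}\label{cor:self-maps}
Suppose that $K_X\equiv0$ and $H^1(X,\sO_X)=0$. Then $X$ has only finitely many indecomposable rational self-maps of each degree.
\end{corollary}

\begin{proof}
By Theorem~\ref{thm:rank-one}, these self-maps define finitely many covers, and two of them define the same cover if and only if they differ by an element of $\Bir(X)$ acting on the source. A birational automorphism of $X$ is an isomorphism in codimension one and preserves the ample class, so it is biregular. As $H^1(X,\sO_X)=0$, the group $\Bir(X)$ is then a linear algebraic group. It is finite because $X$ is not uniruled.
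\end{proof}

\begin{remark}
Indecomposability cannot be dropped from Theorem~\ref{thm:rank-one}. A projective K3 surface is dominated by an elliptic surface, and the quadratic base changes of the latter give infinitely many covers of a fixed degree which are not of general type.

By induction on the degree, Corollary~\ref{cor:self-maps} extends to the self-maps which are compositions of indecomposable maps between $\Q$-factorial terminal varieties of Picard number one with $K\equiv0$. Our argument does not treat self-maps which factor through a variety of larger Picard number.
\end{remark}

\section{On covers of hyperk\"ahler manifolds of any Picard number}\label{sec:hk}

In this section $X$ is a projective hyperk\"ahler manifold of dimension $n=2g$, and $q$ is its Beauville--Bogomolov--Fujiki form. Our goal is the following.

\begin{theorem}\label{thm:hk}
If $b_2(X)\geq5$, then for each $d$ the indecomposable $K$-trivial covers of $X$ of degree $d$ form finitely many orbits under $\Bir(X)$.
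\end{theorem}

A branch divisor of large degree may now stay close to the boundary of the big cone, where Corollary~\ref{cor:big} says nothing. In Section~\ref{ssec:fibrations} we treat the part of the boundary which comes from Lagrangian fibrations. In Section~\ref{ssec:cone} we use the cone theorem to conclude. We begin by reducing the theorem to a bound on the degree of the branch divisor.

\begin{lemma}\label{lem:uniruled}
The components of the branch divisor of a $K$-trivial cover of $X$ are uniruled. There are only finitely many $K$-trivial covers of given degree whose branch divisor has degree below a given bound.
\end{lemma}

\begin{proof}
Let $Y_1$ be a smooth model with a birational morphism to a $\Q$-factorial terminal variety $Y_0$ such that $K_{Y_0}\equiv0$. The image of $E\sim K_{Y_1}$ in $Y_0$ is effective and numerically trivial, hence zero. So the ramified divisors are exceptional over $Y_0$. They are contracted by a minimal model program of $Y_1$ over $Y_0$, and are therefore uniruled; see \cite{BCHM10,Kaw91}. This proves the first statement.

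Suppose that $X$ contained infinitely many uniruled prime divisors of bounded degree. They would be dense in some family of positive dimension, which can be resolved simultaneously over a dense open subset of its base. Uniruledness is invariant under smooth deformation \cite[Section~IV.1]{Kol96}, so the general member of the family would be uniruled, and so would $X$. Thus there are finitely many possible branch divisors, and each of them carries finitely many covers of given degree.
\end{proof}

\subsection{Lagrangian fibrations}\label{ssec:fibrations}

Multiplication along the fibres of a Lagrangian fibration makes a branch divisor more positive on the fibres, and it can be chosen so as to leave the monodromy group unchanged. This improves Corollary~\ref{cor:big} as follows.

\begin{proposition}\label{prop:fibration}
Let $\lambda\colon X\to W$ be a Lagrangian fibration, $L$ the pullback of an ample divisor on $W$, and $A$ a very ample divisor on $X$. For every $d$ and every $\varepsilon>0$, there is an integer $m$ such that every indecomposable cover of degree $d$ with
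\[
\varepsilon A+mL\preceq B
\]
is of general type.
\end{proposition}

\begin{proof}
Let $C=C(n,d)$ be the constant of Theorem~\ref{thm:inequality}. The generic fibre of $\lambda$ is a torsor under an abelian variety, of some finite order $o$. We fix an integer $k\equiv1\pmod{o\cdot d!}$ so large that
\begin{equation}\label{eq:k}
(2n+1)\,C<\varepsilon k^2.
\end{equation}
Since $k\equiv1\pmod o$, multiplication by $k$ induces a self-map of the torsor. This gives a rational map $\mu\colon X\dashrightarrow X$ over $W$, of degree $\ell=k^{2g}$. It restricts to a finite \'etale endomorphism of $X^\circ=X\setminus\Supp\Delta$, where $\Delta\in|m_0L|$ is the pullback of a suitable divisor on $W$. Let $a,b\colon X'\to X$ be a resolution of $\mu$, with $a$ birational and $b=\mu\circ a$, and put $\mu_*=b_*a^*$.

Consider a cover as in the statement, and pull it back along $\mu$. As $\ell$ is prime to $d!$, the field extension defined by $\mu$ is linearly disjoint from the Galois closure of the cover. The pullback is therefore a cover of degree $d$ with the same monodromy group, and so it is indecomposable. Its branch divisor $B'$ agrees with $\mu^{-1}(B)$ on $X^\circ$. In particular $B\leq\mu_*B'+\Delta$. The degree of $\mu_*B'$ is at most a fixed multiple of the degree of $B'$, so $B'$ satisfies \eqref{eq:large} once $m$ is large.

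Choose smooth models $\pi\colon Y_1\to X$ of the cover and $Y_1'\to X'\xrightarrow{a}X$ of its pullback, such that the natural map $\tau\colon Y_1'\to Y_1$, which has degree $\ell$, is a morphism. Theorem~\ref{thm:inequality} gives
\begin{equation}\label{eq:upstairs}
B'_{Y_1'}\preceq C\bigl(K_{Y_1'}+(2n+1)a^*A\bigr).
\end{equation}
We apply $\frac1\ell\tau_*$ to the three terms.
\begin{itemize}
\item Let $R_\tau$ be the ramification divisor of $\tau$. The coefficients of $\tau_*R_\tau$ are less than $\ell$, and its support lies in $\pi^{-1}(\Delta)$ because $\mu$ is finite and \'etale over $X^\circ$. Hence $\frac1\ell\tau_*K_{Y_1'}\preceq E+\pi^*\Delta$.
\item The morphism $b$ is finite and flat away from a subset of codimension $2$ in $X$. By base change, $\tau_*a^*A$ and $\pi^*\mu_*A$ differ by a $\pi$-exceptional divisor.
\item The divisor $\frac1\ell\tau_*B'_{Y_1'}$ is effective, and its non-exceptional part agrees with $B_{Y_1}$ over $X^\circ$. Since $B$ is reduced, it is at least $\pi^*(B-\Delta)$, up to a $\pi$-exceptional divisor.
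\end{itemize}
Thus \eqref{eq:upstairs} yields an effective $\pi$-exceptional divisor $E'$ with
\begin{equation}\label{eq:downstairs}
\pi^*\Bigl(B-(C+1)\Delta-\tfrac{(2n+1)C}{\ell}\,\mu_*A\Bigr)\preceq CE+E'.
\end{equation}

On a general fibre of $\lambda$, the class $\frac1\ell\mu_*A$ is numerically equivalent to $\frac1{k^2}A$. By \eqref{eq:k}, the class $\varepsilon A-\frac{(2n+1)C}{\ell}\mu_*A$ is ample on that fibre, so it becomes big after adding $m_1L$ for some $m_1$. The integers $m_0$ and $m_1$ do not depend on the cover. If $m\geq m_1+(C+1)m_0$, the left-hand side of \eqref{eq:downstairs} is big. Since $E'$ is supported in $E\sim K_{Y_1}$, the variety $Y_1$ is of general type.
\end{proof}

\subsection{The movable cone}\label{ssec:cone}

We recall what we need about divisors on $X$. Distinct prime divisors $D,D'$ satisfy $q(D,D')\geq0$, and the classes in the open positive cone are big. The closed movable cone $\Mov(X)$ consists of the classes $x$ in the closed positive cone with $q(x,D)\geq0$ for every prime divisor $D$; see \cite[Section~4]{Bou04} and \cite[Section~6]{Mar11}.
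\begin{enumerate}[label={\rm(\roman*)}]
\item Every effective divisor has a Zariski decomposition $B=P+\Theta$. Here $P$ and $\Theta$ are effective $\Q$-divisors, $P\in\Mov(X)$, and the components of $\Theta$ are orthogonal to $P$ and have negative definite Gram matrix; see \cite[Section~4]{Bou04}.
\item There is a rational polyhedral cone $\Pi\subset\Mov(X)$ which meets the $\Bir(X)$-orbit of every rational class of $\Mov(X)$; see \cite[Theorem~6.25]{Mar11}.
\item If $b_2(X)\geq5$, every class of $\Pi$ is nef on some hyperk\"ahler birational model of $X$. Indeed, the primitive classes defining the walls of the nef cones have bounded square \cite{AV20}, so finitely many of these cones cover $\Pi$; see \cite{MY15}.
\item A non-zero nef integral class $L$ with $q(L)=0$ has a multiple which is the pullback of an ample class under a Lagrangian fibration; see \cite[Theorem~1.2]{EM26} and \cite{Ope26}.
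\end{enumerate}
Birational hyperk\"ahler manifolds are isomorphic in codimension one, so they have the same covers, with the same branch divisors.

\begin{lemma}\label{lem:exceptional}
The set $\mathcal E$ of prime divisors which are orthogonal to some class $x\in\Pi$ with $q(x)>0$ is finite.
\end{lemma}

\begin{proof}
Every prime divisor is non-negative on $\Pi$. So the set of those orthogonal to $x$ depends only on the smallest face of $\Pi$ containing $x$, and it suffices to show that they are linearly independent. A relation among them gives effective divisors $D_1\equiv D_2$ without common components. Then $q(D_1)=q(D_1,D_2)\geq0$. As $x^\perp$ is negative definite, $D_1=D_2=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hk}]
Suppose that there is an infinite sequence of such covers lying in distinct orbits. By Lemma~\ref{lem:uniruled}, it is enough to show that their branch divisors $B=P+\Theta$ have bounded degree, after acting by $\Bir(X)$ and passing to a subsequence. We may assume that the same one of the following three cases holds for the whole sequence.

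\smallskip
\emph{Case 1: $P=0$.} The components $B_i$ of $B$ have negative definite Gram matrix, with non-negative entries off the diagonal. Hence there are rational numbers $a_i\geq0$ such that $x=A+\sum a_iB_i$ is orthogonal to all the $B_i$. This class lies in $\Mov(X)$, and $q(x)=q(x,A)>0$. By (ii) we may assume that $x\in\Pi$. Then all the $B_i$ belong to the finite set $\mathcal E$, and $B$ has bounded degree because it is reduced.

\smallskip
\emph{Case 2: $P\neq0$ and $q(P)=0$.} We may assume that $P\in\Pi$. An isotropic ray of $\Pi$ is extremal, so we may also assume that all the classes $P$ lie on the same ray. By (iii) and (iv), after replacing $X$ with a birational model, this ray is spanned by the class $L$ of a Lagrangian fibration $\lambda\colon X\to W$.

Since $q(B,L)=0$, every component $D$ of $B$ has $q(D,L)=0$. By the Fujiki relation $D\cdot L^g\cdot A^{g-1}=0$, so $D$ does not dominate $W$. We claim that $D$ lies over the locus of $W$ where $\lambda$ is not a smooth fibration in abelian varieties. Otherwise, a general point $y\in D$ lies on a smooth fibre $\Phi\subset D$. The kernel of the symplectic form on $T_yD$ is
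\[
(T_yD)^\perp\subset(T_y\Phi)^\perp=T_y\Phi.
\]
By Lemma~\ref{lem:uniruled}, a resolution $\wt D$ of $D$ is covered by free rational curves $u\colon\P^1\to\wt D$. They are tangent to this kernel, as there is no non-zero homomorphism $T_{\P^1}\otimes u^*T_{\wt D}\to\sO_{\P^1}$. So they are contained in smooth fibres, which is impossible. This proves the claim, and it follows that $B$ is contained in a fixed divisor.

\smallskip
\emph{Case 3: $q(P)>0$.} We may again assume that $P\in\Pi$. Then $\Theta$ is supported on $\mathcal E$, with coefficients at most $1$, and it remains to bound $P$. The coefficients of $\Theta$ are determined by the equations $q(\Theta,D)=q(B,D)\in\mathbb Z$, where $D$ runs over its components. They therefore have bounded denominators, and all the classes $P$ lie in a fixed lattice. By Gordan's lemma, the points of this lattice in $\Pi$ form a monoid with finitely many non-zero generators $\rho_1,\ldots,\rho_s$. Write
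\[
P=\sum x_i\rho_i,\qquad x_i\in\mathbb Z_{\geq0}.
\]

Suppose that $P$ is unbounded. After passing to a subsequence and renumbering, the set $I=\{i\mid x_i>0\}$ is constant and $x_1\to\infty$. The fixed class $P_0=\sum_{i\in I}\rho_i$ is big, because $P$ is big, and
\[
P_0+(x_1-1)\rho_1\preceq B.
\]
If $q(\rho_1)>0$, then $\rho_1$ is big, and the covers are eventually of general type by Corollary~\ref{cor:big}. If $q(\rho_1)=0$, we pass by (iii) and (iv) to a birational model on which $\rho_1$ defines a Lagrangian fibration. On this model $\varepsilon A\preceq P_0$ for some very ample $A$ and some $\varepsilon>0$, so the covers are eventually of general type by Proposition~\ref{prop:fibration}. Both conclusions contradict their being $K$-trivial.
\end{proof}

\appendix
\section{Extending the local monodromy}

In this appendix we carry out the local computation used in Proposition~\ref{prop:lift}. Let
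\[
\varphi=(x_1,\ldots,x_n)\colon(\C^n,0)\longrightarrow(\C^n,0)
\]
be a holomorphic germ, not necessarily finite, whose Jacobian determinant is $h^{e-1}J$ for some $e\geq2$ and some holomorphic functions $h$ and $J$. Put $v=\{h=0\}$ and $\zeta=\exp(2\pi i/e)$. Let $\xi$ be the holomorphic vector field on the source defined by
\[
\xi(f)\,\mathrm{vol}=dx_1\wedge\dots\wedge dx_{n-1}\wedge df,
\]
where $\mathrm{vol}$ is the standard volume form. Thus $\xi(x_i)=0$ for $i<n$ and $\xi(x_n)=h^{e-1}J$.

At a point of $v$ where $J$ and $\xi(h)$ do not vanish, the functions $x_1,\ldots,x_{n-1},h$ are local coordinates, and $\partial x_n/\partial h$ is $h^{e-1}$ times a unit. So $\varphi$ has the form \eqref{eq:normal-form} there, and the germ $\iota_v$ of Section~\ref{ssec:lifting} is defined. It preserves each integral curve of $\xi$. On such a curve, it is the only automorphism which preserves $x_n$, fixes the point on $v$, and has derivative $\zeta$ at that point.

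\begin{lemma}\label{lem:local}
Let $j\colon(\C^2,0)\to(\C^n,0)$ be a holomorphic germ, with coordinates $(t,u)$ on the source, such that $j(t,0)\in v$. Suppose that $J(j(t,0))$ and $\xi(h)(j(t,0))$ have finite orders $\alpha$ and $\gamma$ at $t=0$, and put $\beta=\max(\alpha,\gamma)$. Then the map
\[
(t,u')\longmapsto\iota_v\bigl(j(t,t^{\beta+\gamma}u')\bigr),
\]
which is defined near the punctured axis $\{u'=0,\ t\neq0\}$, extends holomorphically to a neighbourhood of the origin.
\end{lemma}

\begin{proof}
Let $\Psi(t,u,s)$ be the image of $j(t,u)$ under the flow of $\xi$ at time $s$. Expanding in $u$ and $s$, we have
\begin{align*}
h\circ\Psi&\equiv t^\gamma\epsilon_1(t)\,s+b(t)\,u \pmod{(u,s)^2},\\
J\circ\Psi&\equiv t^\alpha\epsilon_2(t) \pmod{(u,s)},
\end{align*}
where $b$ is holomorphic and $\epsilon_1,\epsilon_2$ are units. We rescale by setting
\[
\Psi'(t,u',s'):=\Psi(t,\,t^{\beta+\gamma}u',\,t^\beta s').
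\]
Since $\beta\geq\alpha$, the function $J\circ\Psi'$ is $t^\alpha$ times a unit. Since $\beta\geq\gamma$, we have $h\circ\Psi'=t^{\beta+\gamma}H$, where $H$ is holomorphic and
\[
H\equiv\epsilon_1(t)\,s'+b(t)\,u'\pmod{(u',s')^2}.
\]
In particular, $(t,u',H)$ are coordinates on $(\C^3,0)$.

For $i<n$, the function $x_i\circ\Psi'$ depends only on $t$ and $u'$. For the last coordinate,
\[
\frac{\partial(x_n\circ\Psi')}{\partial s'}=t^\beta\,(h^{e-1}J)\circ\Psi'=t^\nu H^{e-1}\cdot(\text{unit})
\]
for some $\nu\geq0$. With $t$ and $u'$ fixed, $\partial/\partial s'$ is a unit times $\partial/\partial H$. Integrating with respect to $H$ and extracting an $e$-th root of a unit, we find
\[
x_n\circ\Psi'=f_0(t,u')+t^\nu z^e,\qquad z=H\cdot(\text{unit}).
\]
Hence the automorphism $\sigma\colon(t,u',z)\mapsto(t,u',\zeta z)$ of $(\C^3,0)$ satisfies $\varphi\circ\Psi'\circ\sigma=\varphi\circ\Psi'$.

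Let $t_0\neq0$ be small. For $(t,u')$ close to $(t_0,0)$, the map $s'\mapsto\Psi'(t,u',s')$ parametrises an integral curve of $\xi$ near $j(t_0,0)$. On this curve $\sigma$ preserves $x_n$, fixes the point $H=0$, and has derivative $\zeta$ there. So it induces $\iota_v$, that is, $\Psi'\circ\sigma=\iota_v\circ\Psi'$ near $(t_0,0,0)$. The restriction of $\Psi'\circ\sigma$ to $\{s'=0\}$ is the required extension.
\end{proof}

\end{document}
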